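\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,textwidth=6.5in,textheight=9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\pa}{\partial}

\begin{document}

\title{Periodic circles and integrability for magnetic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a charged particle in a convex planar table with a constant magnetic field. We prove that a real-analytic table other than a disk is not integrable, even near its boundary, for all but countably many values of the Larmor radius. In particular, disks are the only such tables that are integrable on an interval of energies. We prove a similar statement for billiards in potential fields, and show that the magnetic billiard in a noncircular ellipse has positive topological entropy for all weak fields outside a discrete set.
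\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A billiard is regarded as integrable if its phase space, or at least the part close to the boundary, is filled with invariant curves. The Birkhoff--Poritsky problem asks which tables have this property; see \cite{KS18,BM22} for classical billiards. Our subject is the same question for a charged particle.

Let $Q\subset\bR^2$ be a bounded convex domain with smooth boundary, and let $k_{\min}\ge0$ be the minimum of the curvature of $\pa Q$. In a constant magnetic field the particle moves along circular arcs and is reflected elastically at $\pa Q$. Denote by $\beta$ the signed curvature of these arcs. Up to a constant, $\beta$ is the field divided by the speed, so for a fixed field it labels the energy levels. The disk is integrable for every $\beta$. Robnik and Berry \cite{RB85} observed numerically that a field destroys the integrability of the ellipse, and Bialy and Mironov \cite{BM16} proposed the following.

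\begin{conjecture}\label{con.main}
The disk is the only convex table whose billiard in a nonzero constant magnetic field is integrable.
\end{conjecture}

The earlier results known to us use restrictive notions of integrability. Bialy \cite{Bi12} proved that, in a weak field, a table whose \emph{entire} phase cylinder is foliated by invariant circles is a disk. Bialy and Mironov \cite{BM16} for weak fields, and Bialy, Mironov and Shalom \cite{BMS20} for strong fields, showed that a noncircular table has no integral \emph{polynomial in the velocity}, except possibly for finitely many $\beta$. These methods do not apply to analytic integrals, or to foliations defined only near the boundary, which are the notions of the Birkhoff--Poritsky problem.

We use a weaker notion than both. A billiard is \emph{integrable near the boundary} if its glancing orbits are accumulated by invariant circles made of periodic orbits that go once around the table (Definition~\ref{def.int}). A continuous foliation near the boundary implies this, and so does an analytic integral (Proposition~\ref{pro.notions}).

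\begin{theorem}\label{thm.main}
Let $Q$ be a bounded convex domain with $C^\infty$ boundary that is not a disk.
\begin{enumerate}
\item If $\pa Q$ is real-analytic, then the magnetic billiard in $Q$ is integrable near the boundary for at most countably many $\beta\in\bR$.
\item In all cases, the magnetic billiard in $Q$ has a nonconstant real-analytic first integral for at most countably many $\beta\ne0$.
\end{enumerate}
\end{theorem}

There is no assumption of symmetry, of closeness to a disk, or on the size of the field. The theorem proves Conjecture~\ref{con.main} in the analytic category for the billiard as a Hamiltonian system with two degrees of freedom. Namely, if an analytic integral that is not a function of the energy exists on some interval of energies, however short, then $Q$ is a disk. The conjecture can also be read on one energy level at a time. In that form we prove it only outside a countable set of levels, which we do not identify. The ellipse with $\beta=0$ shows that the set in (1) can be nonempty.

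The same proof applies to potential fields, where it says that an integrable wall is itself an orbit. Let $k$ and $\nu$ denote the curvature and the outer unit normal of $\pa Q$.

\begin{theorem}\label{thm.pot}
Let $\pa Q$ be real-analytic with $k>0$, and let $V$ be real-analytic near $\pa Q$. Assume that
\[
e_*:=\max_{\pa Q}\Big(V+\frac{\pa_\nu V}{2k}\Big)>\max_{\pa Q}V.
\]
If the billiard in the potential $V$ is integrable near the boundary for uncountably many energies $e>e_*$, then $\pa Q$ is a periodic orbit of $\ddot x=-\nabla V$ with energy $e_*$.
\end{theorem}

The assumption holds if $\pa_\nu V>0$ at a maximum point of $V|_{\pa Q}$. Hence no such table is integrable under uniform gravity. For $V=|x|^2/2$ only the ellipses centered at the origin can be integrable, and these are classically known to be so \cite{KT91}. For $V=-1/|x|$ one is left with the ellipses having a focus at the origin. See \cite{BBDT25,BT26} for rigidity results on Kepler and two-center billiards obtained by symbolic dynamics.

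For the tables of Robnik and Berry we can go from non-integrability to chaos.

\begin{theorem}\label{thm.ell}
Let $Q$ be a noncircular ellipse and $F_\beta$ its magnetic billiard map. Then the set $\{|\beta|<k_{\min}:h_{top}(F_\beta)=0\}$ has no limit point in $(-k_{\min},k_{\min})$.
\end{theorem}

The strategy comes from the work of Jin and Zhang \cite{JZ22} on lemon billiards. They assume that an invariant curve exists for a set of parameters with a limit point. They continue it analytically in the parameter, rule out every way in which it could break, and arrive at a table whose geometry leaves no room for it. Here the parameter is $\beta$. We move it from the given value, through $0$ if necessary, up to $k_{\min}$. At that value a Larmor circle osculates the boundary, and the argument of Mather \cite{Mat82} for a point of zero curvature excludes the curve.

For circles of periodic points, the continuation step is due to Arnaud, Massetti and Sorrentino \cite{AMS23} and to Fierobe and Sorrentino \cite{FS24}. They proved that in an analytic family of twist maps such a circle exists either for a discrete set of parameters or for all of them. Our contribution is to exclude the second alternative for every noncircular table. This requires a family that is only defined near the boundary and whose twist degenerates at the last parameter. We therefore give a variational proof of the continuation, with a bound that is uniform up to that parameter (Lemma~\ref{lem.apriori}).

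\medskip
\noindent{\bf Organization of the paper.}
Section~\ref{sec.pre} contains definitions and three classical results. In Section~\ref{sec.arcs} we describe the short arcs along the boundary and their generating function. In Section~\ref{sec.min} we express integrability through minimal configurations. Section~\ref{sec.cont} carries out the continuation and proves Theorems~\ref{thm.main} and~\ref{thm.pot}. Theorem~\ref{thm.ell} is proved in Section~\ref{sec.ent}.

\section{Preliminaries}\label{sec.pre}

\subsection{Magnetic systems}
A \emph{magnetic system} on an oriented surface is a pair $(g,b)$, where $g$ is a Riemannian metric and $b$ is a function. Its trajectories are the unit speed curves with geodesic curvature $b$. Let $\gamma$ be a simple closed curve with the table on its left, and let $k$ be its geodesic curvature. We call
\[
\kappa=k-b|_\gamma
\]
the \emph{effective curvature}. It vanishes identically exactly when $\gamma$ is a trajectory. We rescale so that $\gamma$ has length one, and use the arc length $s\in\bR/\bZ$.

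The planar magnetic billiard corresponds to the Euclidean metric and $b=\beta$. A \emph{first integral} of it is a function on $\overline Q\times S^1$ that is constant along the arcs and invariant under the reflections. It is \emph{analytic} if it extends real-analytically to a neighborhood of $\overline Q\times S^1$.

\subsection{Integrability near the boundary}
Suppose that $\kappa>0$. A trajectory leaving $\gamma(s)$ at a small angle $\theta$ with $\gamma'(s)$ soon returns to $\gamma$, at a point $\gamma(s')$ and at a small angle $\theta'$. This defines the billiard map $F(s,\theta)=(s',\theta')$ near the circle $\{\theta=0\}$; see Section~\ref{sec.arcs}.

An \emph{invariant circle} is an $F$-invariant graph of a continuous function $\Theta>0$. We write $f(s)=s'$ for the lift of the induced circle homeomorphism. The circle is \emph{$q$-periodic} if $f^q(s)=s+1$ for all $s$.

\begin{definition}\label{def.int}
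A system with $\kappa>0$ is \emph{integrable near $\gamma$} if every neighborhood of $\{\theta=0\}$ contains a $q$-periodic circle for some $q$.
\end{definition}

In a planar table the particle can glance along $\pa Q$ in either direction. Reversing time exchanges the two directions and replaces $\beta$ by $-\beta$. So we call the billiard with parameter $\beta$ \emph{integrable near the boundary} if, for at least one $\beta'\in\{\beta,-\beta\}$ with $\beta'<k_{\min}$, the system $b=\beta'$ is integrable near the positively oriented boundary. For $\beta\neq0$ the value $\beta'=-|\beta|$ always satisfies $\beta'<k_{\min}$.

\subsection{Three classical results}
The first two are used only in Section~\ref{sec.ent}. They concern $C^1$ twist diffeomorphisms of a closed annulus that preserve an area form on its interior.

\begin{proposition}[Birkhoff; see {\cite[Chapter 13]{KH95}}]\label{pro.birk}
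Every essential invariant simple closed curve is a Lipschitz graph. The Lipschitz constant depends only on the $C^1$ norms of the map and its inverse, and on a lower bound for the twist.
\end{proposition}

\begin{proposition}[Angenent \cite{An92}]\label{pro.ang}
Suppose that the area form is the standard one and that the topological entropy is zero. Then every number between the two boundary rotation numbers is the rotation number of an essential invariant circle.
\end{proposition}

\begin{proposition}[Malgrange {\cite[Chapter VI]{Mal66}}]\label{pro.mal}
A regular $C^\infty$ plane curve that lies in a level set of a nonconstant real-analytic function on a connected open set is real-analytic.
\end{proposition}

\section{Short arcs along the boundary}\label{sec.arcs}

In this section we construct the generating function of the billiard near $\gamma$, with estimates that remain valid when $\kappa$ has zeros.

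Let $\gamma$ be analytic and let $I$ be a nondegenerate compact interval. Let $(g_\lambda,b_\lambda)$, $\lambda\in I$, be magnetic systems near $\gamma$ that are analytic jointly in the point and in $\lambda$. Throughout Sections~\ref{sec.arcs}--\ref{sec.cont} we assume that
\begin{equation}\label{eq.hyp}
\kappa_\lambda\ge0\quad\text{and}\quad\kappa_\lambda\not\equiv0\qquad\text{for every }\lambda\in I.
\end{equation}
By analyticity each $\kappa_\lambda$ has only finitely many zeros. The normalization of the length preserves these assumptions. All constants below are independent of $\lambda$, which we often omit.

Take Fermi coordinates $(t,n)$ along $\gamma$, with $n>0$ in the table. Then $g=m^2dt^2+dn^2$, where $m(t,0)=1$ and $m_n(t,0)=-k(t)$. A graph $n=n(t)$ is a trajectory if and only if it is an extremal of
\[
\cL(t,n,\dot n)=\sqrt{m^2+\dot n^2}-1+\int_0^n(bm)(t,z)\,dz .
\]
The Euler--Lagrange equation has the form
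\begin{equation}\label{eq.EL}
\ddot n=\Phi(t,n,\dot n),\qquad \Phi(t,0,0)=-\kappa(t),
\end{equation}
where $\Phi$ is analytic in all variables, including $\lambda$.

\begin{lemma}\label{lem.arc}
There is $\sigma\in(0,\frac12)$ with the following property. If $0<\ell:=s'-s\le\sigma$, then \eqref{eq.EL} has a unique solution on $[s,s']$ with $n(s)=n(s')=0$ and $|\dot n|\le1$. The slopes $u=\dot n(s)$ and $v=-\dot n(s')$ are analytic in $(s,s',\lambda)$, up to and including $\ell=0$. Moreover:
\begin{enumerate}
\item $n>0$ on $(s,s')$, and $u,v>0$;
\item both $u$ and $v$ equal $\frac12\kappa(s)\ell+O(\ell^2)$;
\item there are functions $c_1,\dots,c_4$ with values in $[\frac12,2]$ such that
\[
\pa_{s'}u=c_1\frac v\ell,\qquad \pa_sv=-c_2\frac u\ell,\qquad
\pa_su=-\kappa(s)+c_3\frac u\ell,\qquad \pa_{s'}v=\kappa(s')-c_4\frac v\ell .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n(s+\ell\tau)=\ell y(\tau)$. The problem becomes
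\[
y''=\ell\,\Phi(s+\ell\tau,\ell y,y'),\qquad y(0)=y(1)=0.
\]
For small $\ell$ the contraction principle gives a unique solution with $|y'|\le1$. By the implicit function theorem it is analytic in $(s,\ell,\lambda)$. It satisfies $y''=-\ell\kappa(s)+O(\ell^2)$, which gives (2).

Along the solution we can write \eqref{eq.EL} as $\ddot n+a_1(t)\dot n+a_0(t)n=-\kappa(t)$, with uniformly bounded $a_0$ and $a_1$. On short intervals this operator satisfies the strong maximum principle and the boundary point lemma. Since $\kappa\ge0$ does not vanish identically on $[s,s']$, we get (1).

The function $\zeta=\pa_sn$ solves the linearization of \eqref{eq.EL}, with $\zeta(s)=-u$ and $\zeta(s')=0$. The coefficients are bounded, so $\dot\zeta=(1+O(\ell))\,u/\ell$ on $[s,s']$. Now $\pa_sv=-\dot\zeta(s')$ and
\[
\pa_su=\ddot n(s)+\dot\zeta(s)=-\kappa(s)+O(u)+\dot\zeta(s).
\]
This gives the second and third formulas of (3) for small $\sigma$. The other two follow in the same way from $\pa_{s'}n$, which vanishes at $s$ and equals $v$ at $s'$.
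\end{proof}

The angles of the arc with $\gamma$ are $\theta(s,s')=\arctan u$ and $\theta'(s,s')=\arctan v$. By (3), $\theta$ is strictly increasing in $s'$ and $\theta'$ is strictly decreasing in $s$. If $\kappa>0$, then (2) shows that $F$ is analytic up to $\{\theta=0\}$, with
\begin{equation}\label{eq.F}
F(s,\theta)=\Big(s+\frac{2\theta}{\kappa(s)}+O(\theta^2),\ \theta+c(s)\theta^2+O(\theta^3)\Big)
\end{equation}
for some function $c$. The same proof gives \eqref{eq.F} for $C^\infty$ data with $\kappa>0$.

Define
\[
E(s,s')=-\int_s^{s'}\cL(t,n,\dot n)\,dt
\]
along the solution of Lemma~\ref{lem.arc}, and put $E(s,s)=0$. At a point with $n=0$ we have $\cL-\dot n\cL_{\dot n}=(1+\dot n^2)^{-1/2}-1$. So the first variation formula gives
\begin{equation}\label{eq.gen}
\pa_1E=-(1-\cos\theta),\qquad \pa_2E=1-\cos\theta' .
\end{equation}
Together with Lemma~\ref{lem.arc}, this shows that for $0<s'-s\le\sigma$
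\begin{equation}\label{eq.twist}
0<E(s,s')\le C(s'-s)^3,\qquad \pa_2E>0,\qquad \pa_1\pa_2E<0 .
\end{equation}

\section{Minimal configurations and invariant circles}\label{sec.min}

In this section we show that integrability makes a certain minimal action constant, and we bound the steps of the minimizers. The arguments with configurations follow Aubry--Mather theory \cite{Ban88}.

For $q\ge1/\sigma$ let $X_q$ be the set of sequences $(s_i)_{i\in\bZ}$ with $s_{i+q}=s_i+1$ and $0\le s_{i+1}-s_i\le\sigma$. Put
\[
\cA\big((s_i)\big)=\sum_{i=0}^{q-1}E(s_i,s_{i+1}),\qquad
W_q(s,\lambda)=\min\{\cA((s_i)):(s_i)\in X_q,\ s_0=s\}.
\]
The steps range over a fixed compact set, so $W_q$ is continuous. A sequence is called \emph{minimal} if it minimizes $\cA$ on all of $X_q$.

\subsection{Integrability and the function $W_q$}
In this subsection $\lambda$ is fixed and $\kappa>0$. We only consider invariant circles with $f(s)-s<\sigma$.

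\begin{lemma}\label{lem.cal}
Let $\Theta$ define an invariant circle, and let $w$ be a primitive of $1-\cos\Theta$. There is a constant $c$ such that
\[
E(s,s')\ge w(s')-w(s)+c\qquad(0\le s'-s\le\sigma),
\]
with equality if and only if $s'=f(s)$.
\end{lemma}

\begin{proof}
Let $\Delta(s,s')=E(s,s')-w(s')+w(s)$. By \eqref{eq.gen} and invariance,
\[
\pa_2\Delta=\cos\theta'(f^{-1}(s'),s')-\cos\theta'(s,s').
\]
Since $\theta'$ decreases in its first argument, this has the sign of $s'-f(s)$. Hence $\Delta(s,\cdot)$ has a strict minimum $c(s)$ at $f(s)$.

Next, $\pa_1\Delta=\cos\theta(s,s')-\cos\Theta(s)$ is continuous and vanishes at $s'=f(s)$. The inequalities $c(t)\le\Delta(t,f(s))$ and $c(s)\le\Delta(s,f(t))$ then give $c(t)-c(s)=o(t-s)$. So $c$ is constant.
\end{proof}

\begin{corollary}\label{cor.cal}
If an invariant circle has rotation number $1/q$, then the minimal sequences in $X_q$ are exactly the periodic orbits of $f$. If the circle is $q$-periodic, then $W_q(\cdot,\lambda)$ is constant.
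\end{corollary}

\begin{proof}
Summing Lemma~\ref{lem.cal} gives $\cA\ge w(1)-w(0)+qc$ on $X_q$, with equality exactly for the orbits of $f$. Such an orbit exists because the rotation number is $1/q$. On a $q$-periodic circle there is one through every point.
\end{proof}

\begin{proposition}\label{pro.notions}
Each of the following statements implies the next.
\begin{enumerate}
\item $F$ has a nonconstant invariant function that is analytic near $\{\theta=0\}$.
\item There is a continuous family of functions $\Theta_r$, $0\le r\le1$, strictly increasing in $r$, with $\Theta_0=0$ and with invariant graphs.
\item The system is integrable near $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j=\sum_ij_i(s)\theta^i$ be as in (1). By \eqref{eq.F}, the terms of order $\theta$ in $j\circ F=j$ give $j_0'=0$. So we may assume that $j_0=0$. Let $j_p$ be the first coefficient that is not identically zero. The terms of order $\theta^{p+1}$ give
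\[
\frac{2}{\kappa}\,j_p'+p\,c\,j_p=0,
\]
so $j_p$ has no zeros. The invariant function $|j|^{1/p}=\theta\,|j_p+O(\theta)|^{1/p}$ then has positive $\theta$-derivative near $\theta=0$. Its level sets give (2).

Assume (2). After discarding the outer leaves, all the maps $f_r$ have steps less than $\sigma$. Their rotation number $\rho(r)$ is continuous, with $\rho(0)=0$ and $\rho(r)>0$ for $r>0$.

Let $1/q<\rho(1)$. Two leaves with rotation number $1/q$ would share an orbit, by Corollary~\ref{cor.cal}. So there is exactly one $r_q$ with $\rho(r_q)=1/q$. It follows that $f_r^q(s)<s+1$ for $r<r_q$ and $f_r^q(s)>s+1$ for $r>r_q$, for all $s$. By continuity the leaf $r_q$ is $q$-periodic. Since $r_q\to0$, we get (3).
\end{proof}

\subsection{A uniform bound on the steps}
We return to the whole family \eqref{eq.hyp}. The next lemma prevents the orbits from leaving the region of Lemma~\ref{lem.arc} during the continuation.

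\begin{lemma}\label{lem.apriori}
There is $q_0$ with the following property. For all $q\ge q_0$, $\lambda\in I$ and $s\in\bR$, every sequence that realizes $W_q(s,\lambda)$ satisfies $0<s_{i+1}-s_i<\sigma/2$ for all $i$.
\end{lemma}

\begin{proof}
Comparison with equally spaced points gives $W_q\le Cq^{-2}$. By \eqref{eq.twist} and compactness, the minimum $\epsilon_0$ of $E(s,s+\sigma/2)$ over all $s$ and $\lambda\in I$ is positive. Choose $q_0\ge1/\sigma$ with $Cq_0^{-2}<\epsilon_0$. Since $E$ is nonnegative and increasing in $s'$, all steps of a minimizer are less than $\sigma/2$.

For $x<y<z\le x+\sigma$ we have
\[
E(x,z)-E(x,y)-E(y,z)=-\int_x^y\!\int_y^z\pa_1\pa_2E>0 .
\]
If some step were zero, we could delete a repeated point and insert the midpoint of a nonzero step. This would keep $s_0$ and lower $\cA$.
\end{proof}

By \eqref{eq.gen}, for $q\geq q_0$ every minimal sequence therefore satisfies the reflection law
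\begin{equation}\label{eq.refl}
v(s_{i-1},s_i)=u(s_i,s_{i+1})\qquad\text{for all }i.
\end{equation}

\section{Continuation of periodic circles}\label{sec.cont}

For $q\ge q_0$ define
\[
Z_q=\{\lambda\in I: W_q(\cdot,\lambda)\text{ is constant}\}.
\]
This set is closed. If $\lambda\in Z_q$, then every sequence that realizes $W_q(s,\lambda)$ is minimal.

\subsection{Analytic dependence}

\begin{lemma}\label{lem.an}
Every $\lambda_0\in Z_q$ has a neighborhood $U$ in $I$ such that $W_q$ is analytic on $\bR\times U$.
\end{lemma}

\begin{proof}
Fix $s$ and let $\lambda=\lambda_0$.

\noindent{\bf Step 1.} The minimizer with $s_0=s$ is unique. Let $(s_i)$ and $(t_i)$ be two minimizers, and put $x_i=\min(s_i,t_i)$ and $y_i=\max(s_i,t_i)$. Both new sequences lie in $X_q$. Since $\pa_1\pa_2E<0$, we have
\[
E(x_i,x_{i+1})+E(y_i,y_{i+1})\le E(s_i,s_{i+1})+E(t_i,t_{i+1}).
\]
So $(x_i)$ and $(y_i)$ are minimal and satisfy \eqref{eq.refl}. Suppose that $x_i=y_i$. The monotonicity of $u$ and $v$ gives
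\[
u(x_i,x_{i+1})=v(x_{i-1},x_i)\ge v(y_{i-1},y_i)=u(y_i,y_{i+1})\ge u(x_i,x_{i+1}).
\]
Hence $x_{i+1}=y_{i+1}$. Starting from $x_0=y_0$, we conclude that the sequences coincide.

\noindent{\bf Step 2.} The minimizer is nondegenerate. The Hessian of $\cA$ at it is a nonnegative quadratic form
\[
H(\xi)=\sum_i a_i\xi_i^2-2\sum_i d_i\xi_i\xi_{i+1},\qquad d_i>0,
\]
on $q$-periodic sequences. Suppose that $\xi_0=0$ and $H(\xi)=0$. Then $H(|\xi|)\le H(\xi)$, so $|\xi|$ lies in the kernel of $H$. That is,
\[
a_i|\xi_i|=d_i|\xi_{i+1}|+d_{i-1}|\xi_{i-1}|\qquad\text{for all }i.
\]
A zero entry forces its neighbors to vanish, so $\xi=0$. Thus $H$ is positive definite on $\{\xi_0=0\}$.

By Step 2 and Lemma~\ref{lem.apriori}, the minimizer continues to a locally unique critical point of $\cA$ in $(s_1,\dots,s_{q-1})$, which is analytic in $(s,\lambda)$. By Step 1 and compactness, the minimizers for nearby $(s,\lambda)$ are close to the given one. So they coincide with this continuation, and $W_q$ is analytic near $(s,\lambda_0)$. The lemma follows by periodicity in $s$.
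\end{proof}

\subsection{Zeros of the effective curvature}
The following is Mather's argument \cite{Mat82} in our setting.

\begin{lemma}\label{lem.flat}
If $\kappa_\lambda(s_*)=0$ for some $s_*$, then $\lambda\notin Z_q$.
\end{lemma}

\begin{proof}
Otherwise there is a minimal sequence with $s_0=s_*$. Let $u=\tan\theta>0$ be the common slope in \eqref{eq.refl} at $i=0$, and let $\ell_\pm$ be the two adjacent steps. By \eqref{eq.gen} and Lemma~\ref{lem.arc}(3),
\begin{align*}
\frac{\pa^2\cA}{\pa s_0^2}
&=\sin\theta\cos^2\theta\,\big(\pa_{s'}v(s_{-1},s_0)-\pa_su(s_0,s_1)\big)\\
&=\sin\theta\cos^2\theta\,\Big(2\kappa_\lambda(s_*)-c_4\frac u{\ell_-}-c_3\frac u{\ell_+}\Big)<0 .
\end{align*}
This is impossible at an interior minimum.
\end{proof}

\subsection{The contradiction}

\begin{theorem}\label{thm.gen}
Assume \eqref{eq.hyp}, and assume that $\kappa_{\lambda_*}$ has a zero for some $\lambda_*\in I$. Then $Z_q$ is finite for every $q\ge q_0$. Consequently there are only countably many $\lambda\in I$ with $\kappa_\lambda>0$ for which the system is integrable near $\gamma$.
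\end{theorem}

\begin{proof}
Suppose that $Z_q$ is infinite. Then the set $Z_q'$ of its limit points is a nonempty closed subset of $Z_q$. Let $\lambda_0\in Z_q'$, and let $U$ be an interval as in Lemma~\ref{lem.an}. For each $s$, the function
\[
\lambda\mapsto W_q(s,\lambda)-W_q(0,\lambda)
\]
is analytic on $U$, and its zeros accumulate at $\lambda_0$. So it vanishes on $U$, and $U\subset Z_q'$. Thus $Z_q'$ is also open in $I$, and $Z_q'=I$. In particular $\lambda_*\in Z_q$, which contradicts Lemma~\ref{lem.flat}.

A $q$-periodic circle close enough to $\{\theta=0\}$ has steps less than $\min(\sigma,1/q_0)$, and hence $q\ge q_0$. By Corollary~\ref{cor.cal}, every integrable parameter therefore lies in $\bigcup_{q\ge q_0}Z_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
(1) Take the Euclidean metric, $b_\lambda=\lambda$ and $I=[-N,k_{\min}]$, where $N$ is a positive integer. Then $\kappa_\lambda=k-\lambda\ge0$. Since $Q$ is not a disk, $k$ is not constant, and \eqref{eq.hyp} holds. For $\lambda_*=k_{\min}$ the effective curvature has a zero. Apply Theorem~\ref{thm.gen} and take the union over $N$.

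(2) Let $J$ be a nonconstant analytic first integral for some $\beta\ne0$. Reversing time, we may assume that $\beta<0$, so that $\kappa=k-\beta>0$. Let $R_\theta$ be the rotation by $\theta$. The function $j(s,\theta)=J(\gamma(s),R_\theta\gamma'(s))$ is smooth and $F$-invariant. By \eqref{eq.F}, $j(s,0)$ is constant.

We claim that $\pa Q$ is analytic. The center $P=x+\beta^{-1}R_{\pi/2}\xi$ of the Larmor circle is a submersion on the space of unit vectors $(x,\xi)$, and its fibers are the orbits of the free motion. So locally $J=\Psi(P)$, with $\Psi$ analytic and nonconstant. The curve $P(s)=\gamma(s)+\beta^{-1}R_{\pi/2}\gamma'(s)$ lies locally in a level set of $\Psi$. It is regular, because $P'=(1-k/\beta)\gamma'$. By Proposition~\ref{pro.mal} it is analytic, and so is its parallel curve $\pa Q$.

Now $j$ is analytic. It is nonconstant near $\{\theta=0\}$, since the short arcs fill an open subset of $Q\times S^1$. By Proposition~\ref{pro.notions} the billiard is integrable near the boundary. So if the set in (2) is nonempty, then (1) applies and this set is contained in the countable set of (1).
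\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.pot}]
The orbits of energy $e$ are the geodesics of the Jacobi metric $g_e=2(e-V)|dx|^2$, and the reflection law is conformally invariant. So integrability near the boundary refers to the system $(g_e,0)$. For $e\ge e_*$ the metric $g_e$ is positive near $\pa Q$, and the geodesic curvature of $\pa Q$ is
\[
\kappa_e=\frac{2k}{(2(e-V))^{3/2}}\Big(e-V-\frac{\pa_\nu V}{2k}\Big).
\]
It is positive for $e>e_*$. For $e=e_*$ it is nonnegative and has a zero. If $\kappa_{e_*}\not\equiv0$, then Theorem~\ref{thm.gen} on the intervals $[e_*,e_*+N]$ leaves only countably many integrable energies. Hence $\kappa_{e_*}\equiv0$, and $\pa Q$ is a closed geodesic of $g_{e_*}$.
\end{proof}

\begin{remark}
Theorem~\ref{thm.gen} uses neither convexity nor flatness. Let $\gamma$ be a simple closed analytic curve with nonconstant geodesic curvature on any oriented analytic surface, such as the sphere or the hyperbolic plane. Then the system $b=\beta$ is integrable near $\gamma$ for at most countably many $\beta<\min k$.
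\end{remark}

\section{Heteroclinic connections and topological entropy}\label{sec.ent}

In this section the object to be continued is a saddle connection, as in \cite{JZ22}. This is possible because the longest orbit of period two does not bifurcate when the field changes.

Let $Q$ be analytic, with $k>0$ and perimeter one, and let $\beta\in K:=(-k_{\min},k_{\min})$. We recall two facts from Berglund and Kunz \cite{BK96}. The map $F_\beta$ is a twist diffeomorphism of $\bR/\bZ\times[0,\pi]$ that preserves $\sin\theta\,ds\wedge d\theta$ and has boundary rotation numbers $0$ and $1$. Both boundary circles are accumulated by smooth invariant circles. The map is analytic jointly in the point and in $\beta$; near the boundary this is Lemma~\ref{lem.arc}.

For $0<s'-s<1$, let $d$ be the length of the chord from $\gamma(s)$ to $\gamma(s')$, and let $\alpha,\alpha'$ be its angles with $\gamma$. Let $A$ be the area between the chord and $\gamma([s,s'])$. With $\sin\chi=\beta d/2$, the Larmor arc has angles $\theta=\alpha-\chi$ and $\theta'=\alpha'-\chi$. Put
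\begin{equation}\label{eq.Eglobal}
E_\beta(s,s')=s'-s-G_\beta(d)-\beta A,\qquad G_\beta(d)=\int_0^d\sqrt{1-\beta^2t^2/4}\,dt .
\end{equation}
We have
\[
\pa_sd=-\cos\alpha,\quad \pa_{s'}d=\cos\alpha',\quad \pa_sA=-\tfrac12d\sin\alpha,\quad \pa_{s'}A=\tfrac12d\sin\alpha'.
\]
So $E_\beta$ satisfies \eqref{eq.gen}. Also $\pa_s\theta'=-\sin\theta/(d\cos\chi)<0$. Hence Lemma~\ref{lem.cal} and Corollary~\ref{cor.cal} hold on the whole annulus, with $\sigma=1$.

\subsection{The orbit along the diameter}
Assume that $Q$ has exactly one diameter, and that the orbit along it is hyperbolic for $F_0$. This is the case for noncircular ellipses.

\begin{lemma}\label{lem.diam}
For every $\beta\in K$, the only minimal sequences of period two are given by the endpoints of the diameter. The corresponding orbit $\{P,P'\}$ of $F_\beta$ is hyperbolic.
\end{lemma}

\begin{proof}
We have $E_\beta(s,s')+E_\beta(s',s+1)=1-2G_\beta(d)-\beta|Q|$, and $G_\beta$ is strictly increasing. This proves the first claim.

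At the diameter $\alpha=\alpha'=\pi/2$. So the first derivatives of $d$ and the second derivatives of $A$ vanish there. Hence the second derivatives of $E_\beta$ are $\cos\chi$ times those of $E_0$. The linearized recurrence along the orbit is therefore independent of $\beta$.
\end{proof}

Consider an invariant circle of rotation number $1/2$. By Corollary~\ref{cor.cal} its only periodic points are $P$ and $P'$. The map $f$ exchanges the two arcs between them, so either $f^2(s)\ge s+1$ for all $s$, or $f^2(s)\le s+1$ for all $s$. Let $Z^+$ and $Z^-$ be the sets of $\beta\in K$ for which a circle of the first or of the second type exists.

Each open arc of such a circle is at once an unstable branch of one of $P,P'$ and a stable branch of the other. The type determines which branches occur, so the circle of a given type is unique.

\begin{proposition}\label{pro.dich}
If $h_{top}(F_\beta)=0$, then $\beta\in Z^+\cup Z^-$. Each of the sets $Z^\pm$ either has no limit point in $K$ or equals $K$. In the latter case, the two closed arcs of the circle are graphs of functions analytic in $(s,\beta)$.
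\end{proposition}

\begin{proof}
Restrict $F_\beta$ to the annulus between two smooth invariant circles close to the boundary. A change of coordinates that preserves the verticals makes this annulus and its area form standard. The first claim then follows from Propositions~\ref{pro.ang} and~\ref{pro.birk}.

The set $Z^+$ is closed in $K$. Indeed, by Proposition~\ref{pro.birk} the circles are graphs with locally uniform Lipschitz constants. A limit of them is an invariant graph with rotation number $1/2$ and $f^2(s)\ge s+1$. It misses the boundary of the annulus, which consists of fixed points.

Let $\beta_0$ be a limit point of $Z^+$, and consider one arc of the circle for $\beta_0$. It is an analytic curve and a Lipschitz graph, so its tangent is never vertical. Choose a compact interval $J$ in its open projection whose interior contains a closed fundamental domain of $s\mapsto f^2(s)-1$.

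Compact pieces of stable and unstable manifolds depend analytically on $\beta$. So near $\beta_0$ the unstable branch, from its fixed point to the far end of $J$, is the graph of a function $\Theta^u(s,\beta)$ analytic in both variables. Likewise the stable branch, from its own fixed point across $J$, is the graph of an analytic function $\Theta^s(s,\beta)$.

For $\beta\in Z^+$ near $\beta_0$, both graphs lie on the invariant circle, so $\Theta^u=\Theta^s$ on $J$. Since these parameters accumulate at $\beta_0$, the equality holds for all $\beta$ near $\beta_0$. As $J$ contains a fundamental domain, the two graphs join into a heteroclinic connection. Together with its image under $F_\beta$ it forms an invariant circle of the first type.

Thus the set of limit points of $Z^+$ is open and closed in $K$, and the proof also gives the stated analyticity. The case of $Z^-$ is the same.
\end{proof}

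\subsection{The ellipse}
It remains to exclude $Z^\pm=K$ for the ellipse. We do this by a Poincar\'e--Melnikov computation at $\beta=0$. The use of a meromorphic sum follows Delshams and Ram\'irez-Ros \cite{DR96}.

\begin{proof}[Proof of Theorem~\ref{thm.ell}]
Suppose that the zero entropy parameters have a limit point in $K$. By Proposition~\ref{pro.dich}, one of the sets $Z^\pm$ equals $K$. Lemma~\ref{lem.cal} gives
\[
E_\beta(s,f_\beta(s))=w_\beta(f_\beta(s))-w_\beta(s)+c_\beta,\qquad w_\beta(0)=0.
\]
Differentiate at $\beta=0$, and denote this derivative by a dot. The terms containing $\dot f$ cancel by \eqref{eq.gen}, and $G_\beta$ is even in $\beta$. So
\[
-A(s,f_0(s))=\dot w(f_0(s))-\dot w(s)+\dot c .
\]
Here $\dot w$ is continuous and $\delta=\dot w(s+1)-\dot w(s)$ is constant. Summing along the diameter gives $|Q|=-\delta-2\dot c$. Hence every orbit $s_n=f_0^n(s_0)$ satisfies
\[
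\sum_{n=-2N}^{2N-1}\Big(A(s_n,s_{n+1})-\tfrac12|Q|\Big)=\dot w(s_{-2N}+N)-\dot w(s_{2N}-N).
\]
As $N\to\infty$, the two arguments on the right tend to the ends of the arc containing $s_0$. So the sum over $n\in\bZ$ does not depend on the point $s_0$ of that arc.

Write the ellipse as $(a_1\cos\phi,a_2\sin\phi)$, with foci $(\pm a_0,0)$. For $\beta=0$ the two circles of rotation number $1/2$ consist of the chords through the foci. The chord with endpoints $\phi,\phi'$ passes through $(\pm a_0,0)$ if and only if
\[
\tan\frac\phi2\,\tan\frac{\phi'}2=-\frac{a_1\mp a_0}{a_1\pm a_0}.
\]
So the orbits starting on the upper half of the ellipse are $\phi_n=n\pi+\psi_n$, where
\[
\tan\frac{\psi_n}2=e^{t+n\tau},\qquad t\in\bR,\qquad \tau=\pm\log\frac{a_1+a_0}{a_1-a_0}\neq0 .
\]
The area cut off by a chord is
\[
A(s_n,s_{n+1})=\tfrac12a_1a_2\big(\pi+\psi_{n+1}-\psi_n+\sin(\psi_{n+1}-\psi_n)\big).
\]
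The differences $\psi_{n+1}-\psi_n$ sum to $\pm\pi$. Therefore the function
\[
M(t)=\sum_{n\in\bZ}\sin(\psi_{n+1}-\psi_n)
=\sum_{n\in\bZ}\frac{\sinh(t+(n+1)\tau)-\sinh(t+n\tau)}{\cosh(t+n\tau)\,\cosh(t+(n+1)\tau)}
\]
is constant on $\bR$.

The series defines a meromorphic function on $\mathbb C$ with $M(t+i\pi)=-M(t)$. So the constant is zero. But for real $t$ every term has the sign of $\tau$. This contradiction proves the theorem.
\end{proof}

\begin{remark}
By Proposition~\ref{pro.dich}, the conclusion of Theorem~\ref{thm.ell} also holds for every table as in Lemma~\ref{lem.diam} whose classical billiard has no invariant circle of rotation number $1/2$. See \cite{BFLS26} for the splitting of separatrices in generic analytic tables.

In a table of constant width, on the other hand, \eqref{eq.Eglobal} shows that every boundary point lies on a minimal orbit of period two, for every $\beta\in K$. So the restriction to large $q$ in Theorem~\ref{thm.gen} reflects a real phenomenon.
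\end{remark}

\begin{thebibliography}{BBDT25}

\bibitem[An92]{An92} S. B. Angenent, A remark on the topological entropy and invariant circles of an area preserving twistmap, in \emph{Twist Mappings and Their Applications}, IMA Vol. Math. Appl. 44, Springer, 1992, 1--5.

\bibitem[AMS23]{AMS23} M.-C. Arnaud, J. E. Massetti and A. Sorrentino, On the fragility of periodic tori for families of symplectic twist maps, \emph{Adv. Math.} 429 (2023); arXiv:2202.00313.

\bibitem[BFLS26]{BFLS26} I. Baldom\'a, A. Florio, M. Leguil and T. M-Seara, Chaoticity of generic analytic convex billiards, arXiv:2605.19897.

\bibitem[Ban88]{Ban88} V. Bangert, Mather sets for twist maps and geodesics on tori, \emph{Dynamics Reported} 1 (1988), 1--56.

\bibitem[BBDT25]{BBDT25} S. Baranzini, V. Barutello, I. De Blasi and S. Terracini, On the Birkhoff conjecture for Kepler billiards, preprint, 2025.

\bibitem[BT26]{BT26} S. Baranzini and S. Terracini, Analytic rigidity and symbolic dynamics for two-centre billiards, arXiv:2609.02310.

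\bibitem[BK96]{BK96} N. Berglund and H. Kunz, Integrability and ergodicity of classical billiards in a magnetic field, \emph{J. Stat. Phys.} 83 (1996), 81--126.

\bibitem[Bi12]{Bi12} M. Bialy, On totally integrable magnetic billiards on constant curvature surface, \emph{Electron. Res. Announc. Math. Sci.} 19 (2012), 112--119.

\bibitem[BM16]{BM16} M. Bialy and A. E. Mironov, Algebraic non-integrability of magnetic billiards, \emph{J. Phys. A} 49 (2016), 455101.

\bibitem[BM22]{BM22} M. Bialy and A. E. Mironov, The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables, \emph{Ann. of Math.} 196 (2022), 389--413.

\bibitem[BMS20]{BMS20} M. Bialy, A. E. Mironov and L. Shalom, Magnetic billiards: non-integrability for strong magnetic field; Gutkin type examples, \emph{J. Geom. Phys.} 154 (2020), 103716.

\bibitem[DR96]{DR96} A. Delshams and R. Ram\'irez-Ros, Poincar\'e--Melnikov--Arnold method for analytic planar maps, \emph{Nonlinearity} 9 (1996), 1--26.

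\bibitem[FS24]{FS24} C. Fierobe and A. Sorrentino, On the existence of periodic invariant curves for analytic families of twist maps and billiards, arXiv:2407.17090.

\bibitem[JZ22]{JZ22} X. Jin and P. Zhang, Homoclinic and heteroclinic intersections for lemon billiards, arXiv:2203.06477.

\bibitem[KS18]{KS18} V. Kaloshin and A. Sorrentino, On the local Birkhoff conjecture for convex billiards, \emph{Ann. of Math.} 188 (2018), 315--380.

\bibitem[KH95]{KH95} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem[KT91]{KT91} V. V. Kozlov and D. V. Treshchev, \emph{Billiards: A Genetic Introduction to the Dynamics of Systems with Impacts}, American Mathematical Society, 1991.

\bibitem[Mal66]{Mal66} B. Malgrange, \emph{Ideals of Differentiable Functions}, Oxford University Press, 1966.

\bibitem[Mat82]{Mat82} J. N. Mather, Glancing billiards, \emph{Ergodic Theory Dynam. Systems} 2 (1982), 397--403.

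\bibitem[RB85]{RB85} M. Robnik and M. V. Berry, Classical billiards in magnetic fields, \emph{J. Phys. A} 18 (1985), 1361--1378.

\end{thebibliography}

\end{document}
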